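\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lint}{\llbracket}
\newcommand{\rint}{\rrbracket}
\newcommand{\gep}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\tmix}{t_{\mathrm{mix}}^{N,k}}
\newcommand{\trel}{t_{\mathrm{rel}}^{N,k}}
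\newcommand{\dd}{\mathrm d}

\title[Biased exclusion on a percolation cluster]{Mixing time for the biased exclusion process on a supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the simple exclusion process, biased along the first axis, on the giant cluster of supercritical bond percolation in the cylinder $\lint 1,N\rint\times(\bbZ/N\bbZ)^{d-1}$, $d\ge3$. We prove that with high probability, simultaneously for every number of particles, the mixing time is
$$N^{\max(2,\,d/\gamma)+o(1)},$$
where $\gamma$ is the trapping exponent of a single biased walker identified by Fribergh and Hammond. There is thus a transition from a diffusive to a trapped phase at $\gamma=d/2$. The third phase found by Lacoin and Yang in dimension one, where mixing is limited by the flow of particles, does not occur. When $\gamma>d/2$, and in particular for the asymmetric exclusion process on the full cylinder, the mixing time is $N^2$ up to a power of $\log N$.
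\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The exclusion process is the basic model of a lattice gas with hard-core interaction. When the gas is pushed by an external field, disorder can change its relaxation drastically, because the field drives particles into \textit{traps} which they can only leave by moving against it.

Lacoin and Yang \cite{LY24} studied this effect on a segment of length $N$ with IID random drifts. For $N^{\beta}$ particles they showed that the mixing time is at most a power of $N$ and at least
\begin{equation}\label{eq:LY}
N^{\max\left(1,\frac1\lambda,\beta+\frac1{2\lambda}\right)+o(1)},
\end{equation}
where $\lambda$ is the tail exponent of the time spent by one walker in a trap. They conjectured that \eqref{eq:LY} is sharp. The last term in the maximum is a collective effect: all the particles have to queue in order to cross the deepest trap.

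The question behind their work is how traps and exclusion together determine the time a driven gas needs to reach equilibrium. We answer it, at the level of the exponent, for the standard model of a disordered medium in dimension $d\ge 3$. Two mechanisms give lower bounds.
\begin{itemize}
\item[$(i)$] The particles pile up at one end of the system, and the surface of the pile flattens by diffusion. This takes time $N^2$.
\item[$(ii)$] A particle placed in the deepest trap needs time $N^{d/\gamma}$ to get out.
\end{itemize}
Our main result is a matching upper bound: whatever the number of particles, nothing else slows the system down by a power of $N$.

\subsection{The exclusion process on a percolation cluster}

In the model we consider, which goes back to Ramaswamy and Barma \cite{RB87}, each particle tries to jump to neighboring sites and favors one direction. A jump is cancelled if the edge is closed or the target is occupied.

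The usual tools do not give the mixing time of this process. The one-dimensional arguments rely on a partial order on configurations with a given number of particles, and on the censoring inequality which comes with it. This order is lost in higher dimension \cite{Lac22}. Functional inequalities lose powers of $N$. The bound through the spectral gap loses a factor $N^{d+1}$ at positive density, and in the trapped phase the logarithmic Sobolev inequality loses a factor $N$ (see Section \ref{sec:trap}).

We prove instead an entropy inequality which holds after integration in time. It has a static part and a dynamic part.
\begin{itemize}
\item The relative entropy is bounded by a multiple of its rate of dissipation, plus a term which counts the particles and holes caught in very deep traps.
\item A particle in such a trap can be given priority over all others, and then moves as a free walker. Once out, it dissipates entropy along its whole trajectory. Deep traps are far apart, so the contributions of different traps add up.
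\end{itemize}

\section{Model and result}

\subsection{Biased random walk on the infinite cluster}

Fix $d\ge3$, a percolation parameter $p\in(p_c(\bbZ^d),1]$ and a bias $b>0$. Let $\bbP$ be the law of bond percolation with parameter $p$. The first coordinate $x_1$ of a site is its \textit{level}. Levels increase from left to right, and the other coordinates are called \textit{transverse}.

For $x$ in the infinite cluster of $\bbZ^d$, let $\BK(x)$ be the smallest $h$ such that $x$ is connected to infinity inside $\{y: y_1\ge x_1-h\}$. Set $\BK(x)=0$ for the other sites. For $p<1$, Fribergh and Hammond \cite[Proposition 1.1]{FH14} proved that the limit
\begin{equation}\label{eq:zeta}
\zeta:=-\lim_{h\to\infty}h^{-1}\log\bbP[\BK(0)>h]
\end{equation}
exists in $(0,\infty)$. We set
$$\gamma:=\zeta/b,\qquad\text{and }\gamma:=\infty\text{ if }p=1.$$
The walk with conductances $e^{b(x_1+y_1)/2}$ on the open edges has positive speed if $\gamma>1$, and moves a distance $t^{\gamma+o(1)}$ in time $t$ if $\gamma<1$ \cite{FH14}. So $\gamma$ plays the role of $\lambda$ in \eqref{eq:LY}.

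\subsection{The exclusion process}

\subsubsection{Definition}
Perform bond percolation on $\Lambda:=\lint1,N\rint\times(\bbZ/N\bbZ)^{d-1}$. Let $\cC$ be the largest open cluster and $n:=|\cC|$. For $1\le k<n$, the state space is the set of $\eta\in\{0,1\}^{\cC}$ with $k$ ones (particles) and $n-k$ zeros (holes). The generator is
$$\mathcal Lg(\eta):=\sum_{(x,y):\,\{x,y\}\text{ open}}e^{b(y_1-x_1)/2}\,\eta_x(1-\eta_y)\,[g(\eta^{xy})-g(\eta)],$$
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. The process is irreducible, and reversible for
$$\pi(\eta)\propto e^{bU(\eta)},\qquad U(\eta):=\sum_{x\in\cC}x_1\eta_x .$$
Exchanging particles with holes and left with right gives the same process with $n-k$ particles on the reflected cluster. We therefore state the results for $k\le n/2$.

\subsubsection{Mixing time and spectral gap}
Let $(P_t)$ be the semigroup and $\cE(g):=-\pi(g\,\mathcal Lg)$ the Dirichlet form. We set
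$$\tmix:=\inf\Big\{t:\max_\eta\|P_t(\eta,\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac14\Big\},\qquad \trel:=\sup_{g\text{ nonconstant}}\frac{\Var_\pi(g)}{\cE(g)}.$$
Recall that $\tmix\ge(\log2)\,\trel$ \cite[Chapters 12 and 20]{LP17}.

\subsection{Results}

We write w.h.p.\ for ``with $\bbP$-probability tending to one as $N\to\infty$''.

\begin{theorem}\label{th:ub}
For every $\gep>0$, w.h.p.
$$\max_{1\le k\le n/2}\tmix\le N^{\max(2,d/\gamma)+\gep}.$$
If $\gamma>d/2$, there is $C=C(d,p,b)$ such that w.h.p.\ $\max_{k}\tmix\le N^2(\log N)^C$.
\end{theorem}

\begin{theorem}\label{th:lb}
There is $c=c(d,p,b)>0$ such that for every $\gep>0$, w.h.p.
$$\min_{1\le k\le n/2}\trel\ge\max\big(cN^2,\,N^{d/\gamma-\gep}\big).$$
\end{theorem}

\begin{corollary}
As $N\to\infty$, in probability,
$$\max_{1\le k\le n/2}\left|\frac{\log\tmix}{\log N}-\max\Big(2,\frac d\gamma\Big)\right|\longrightarrow0,$$
and the same holds for $\trel$.
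\end{corollary}

\subsection{Related work}

\subsubsection{Dimension one}
The homogeneous asymmetric process mixes in linear time \cite{BBHM05}, with cutoff \cite{LL19}. Random environments were considered in \cite{GK13} for one particle, and in \cite{Sch19,LY24} for many.

\subsubsection{Higher dimension}
Much is known for the symmetric process, whose density solves a linear equation: see \cite{Mor06} for the torus and \cite{Oli13,HKS26} for general graphs. For the biased process with closed boundaries, the closest results are due to Caputo and Martinelli. They found the order of the spectral gap in a homogeneous cylinder \cite{CM02}, and proved a uniform gap for a version with long transverse jumps \cite{CM03}. We use the latter result below. We are not aware of an earlier determination of the mixing exponent in this setting, even for $p=1$.

\subsubsection{Percolation clusters}
The slowdown of a single walker by a strong bias was proved in \cite{BGP03,Szn03}, and the transition was shown to be sharp in \cite{FH14}. The model with exclusion has been studied in the physics literature, see \cite{RB87,IBSD25}.

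\subsubsection{Methods}
Several ingredients are adapted from earlier work. Lemma \ref{lem:move} is a moving particle lemma in the tradition of \cite{Qua92}, and the paths in its second part refine those of \cite[Section 4.2]{LY24}. Bounding the time integral of the Dirichlet form by the initial entropy is the method of \cite{GPV88}. Estimate \eqref{eq:animal} is a bound on greedy lattice animals as in \cite{CGGK93}. The final passage from entropy to total variation is as in \cite{Sal24}.

\subsection{Interpretation of the results and open questions}

The exponent does not depend on $k$: in this sense the gas mixes as fast as a single particle, in contrast with \eqref{eq:LY}. The transition occurs at $b=2\zeta/d$, which lies inside the ballistic phase $b<\zeta$ of the walk. The reason is that a walker crossing the system sees about $N$ traps, while the worst initial condition can use any of the $N^d$ available ones.

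The assumption $d\ge3$ is used to go around obstacles inside a slab of bounded thickness, and in the treatment of deep traps. Neither is needed when $p=1$, and in that case the proofs also cover $d=2$. We do not treat $d=2$ with $p<1$. There the surface of the pile is one-dimensional and has to cross the obstacles it meets, and we expect the exponent to depend on $k$. We also leave open whether there is cutoff when $\gamma>d/2$.

\subsection*{Organization}
Section \ref{sec:prelim} contains the percolation estimates and the basic tools. Section \ref{sec:static} contains the static inequalities. Theorem \ref{th:lb} is proved in Section \ref{sec:lb} and Theorem \ref{th:ub} in Section \ref{sec:ub}.

\subsection*{Notation}
Throughout, $N$ is large, and we fix $\alpha\ge1$ with $\alpha>d/\gamma$. We set
$$\kappa:=\max(2,\alpha),\qquad s:=N^{d-1},\qquad L:=\lceil(\log N)^3\rceil .$$
Constants $c,C$ may depend on $d,p,b,\alpha,\gep$ but not on $N$ or $k$. We write $A\lesssim B$ for $A\le(\log N)^CB$, and $\err$ for any quantity bounded by $N^Ce^{-bL}$. Distances are in the supremum norm, and $B(x,r)$ is the closed ball in $\Lambda$. We let $\cC_j$ be the set of sites of $\cC$ at level $j$, and $s_j:=|\cC_j|$. The \textit{oscillation} of a path is the difference between its largest and smallest levels.

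\section{Technical preliminaries}\label{sec:prelim}

\subsection{Geometry of the cluster}

The upper bound uses the environment only through the following properties. The sites $a(v)$, called \textit{anchors}, form a well connected copy of the lattice inside $\cC$. The number $\tau_x$ measures the cost of reaching an anchor from $x$.

\begin{proposition}\label{prop:geo}
There are $\delta>0$ and an integer $C_0\ge2$ such that w.h.p.\ there exist maps $a:\Lambda\to\cC$ and $\tau:\cC\to[1,N^\alpha]$ with the following properties.
\begin{itemize}
\item[(G1)] $s_j\ge\delta s$ for all $j$, and the cluster of any $x\notin\cC$ is contained in $B(x,L)$.
\item[(G2)] $a(v)$ has the same level as $v$, $|a(v)-v|\le L$, and $\tau_{a(v)}\le C_0$.
\item[(G3)] If $x,y\in\cC$, $|x_1-y_1|\le1$ and $|x-y|\le3L$, then $x$ and $y$ are joined by an open path in $B(x,20L)$ whose oscillation $r$ satisfies $e^{br}\le C_0\tau_x\tau_y$.
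\item[(G4)] For $1\le R\le N$, every ball of radius $R$ contains at most $L^{C_0}$ sites with $\tau_x>R^\alpha$.
\end{itemize}
\end{proposition}

Such an environment is called \textit{regular}. For $p=1$ take $a(v)=v$ and $\tau\equiv1$. In the rest of this subsection $p<1$.

We use two classical facts. First, slabs of $\bbZ^d$ with $K$ levels percolate when $K$ is large enough \cite{GM90}. Second, call a cube of side $m$ \textit{good} if percolation restricted to it has a cluster joining each pair of opposite faces, and no other cluster of diameter at least $m/10$. Then, by \cite[Section 3]{Pis96} (see also \cite{PP96}),
\begin{equation}\label{eq:good}
\bbP[\text{a given cube of side $m$ is not good}]\le Ce^{-cm}.
\end{equation}

For an interval $I\subset\lint1,N\rint$ containing $x_1$, let $C_I(x)$ be the cluster of $x$ in the slab formed by the levels in $I$. Say that $x$ is \textit{$I$-wide} if $C_I(x)$ reaches transverse distance $L$ from $x$.

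\begin{lemma}\label{lem:slab}
If $K$ is large enough, then w.h.p.\ the following holds for all $I$ with $K\le|I|\le(\log N)^{3/2}$.
\begin{itemize}
\item[(a)] Every site of the slab is within distance $L$ of an $I$-wide site of the same level.
\item[(b)] Two $I$-wide sites $x,y$ with $|x-y|\le3L$ are joined by an open path contained in the slab and in $B(x,20L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $I$ and a site $v$ of the slab, and let $m=|I|$. Cover the part of the slab within distance $10L$ of $v$ by cubes of side $m$ whose centers form a transverse grid of mesh $\lfloor m/4\rfloor$. The crossing clusters of neighboring good cubes intersect.

By \eqref{eq:good}, the bad cubes form a finitely dependent site percolation in dimension $d-1$, whose density is small if $K$ is large. By a Peierls argument, outside an event of probability $L^de^{-cL/m}$, every $*$-connected set of bad cubes has diameter less than $L/100$. This bound allows a union over $I$ and $v$.

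Since $d-1\ge2$, the outer boundary of a $*$-connected component of bad cubes is a connected set of good cubes \cite[Lemma 2.1]{DP96}. Consider the good cubes within distance $9L$ of $v$ which are not surrounded by such a component. By following outer boundaries, we can join any two of them through good cubes. Their crossing clusters thus belong to one cluster of the covered region, and this gives (a).

An open path of transverse diameter $L$ starting within distance $3L$ of $v$ passes within transverse distance $m/4$ of the center of one of these cubes. It has a piece of diameter at least $m/10$ in that cube, so it meets the same cluster. This gives (b).
\end{proof}

Let $r_*:=\lfloor\alpha b^{-1}\log N\rfloor$. For $r\le r_*$, let $A_r(x)$ be the event that for some $I\ni x_1$ with $|I|=r+1$, the site $x$ is not $I$-wide and $C_I(x)$ meets both extreme levels of $I$. It depends only on the edges in $B(x,L)$. It describes a narrow tube which may be open at both ends. We show that such a tube is essentially no more likely than a trap of the same length.

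\begin{lemma}\label{lem:tube}
For every $\zeta'<\zeta$ we have $\bbP[A_r(x)]\lesssim e^{-\zeta'r}$, uniformly in $x$ and $r\le r_*$.
\end{lemma}

\begin{proof}
Work in $\bbZ^d$. Let $A$ be the event that the cluster of $0$ in the slab of levels $\lint0,r\rint$ reaches level $r$ and stays within transverse distance $2L$ of $0$. Summing over $I$ and over a site of $C_I(x)$ in its first level gives $\bbP[A_r(x)]\lesssim\bbP[A]$.

Let $E_m$ be the set of sites of level $m$ which are connected to $0$ within the levels $\lint0,m\rint$. On $A$ it is nonempty for all $m\le r$. Fix a small $\theta>0$, and let $m_i:=\lceil(1-\theta)r\rceil+iK$ for $0\le i<\lfloor(\theta r-1)/K\rfloor$.

For a site $y$ of level $m$, consider the event that the edge $\{y,y+e_1\}$ is open and that $y+e_1$ lies in an infinite cluster of the slab $\lint m+1,m+K\rint$. These events have the same positive probability, and their covariances tend to zero with the distance. By Chebyshev's inequality, the probability that none of them occurs for $y$ in a given set of more than $M$ sites is at most some $\psi(M)$, with $\psi(M)\to0$ as $M\to\infty$. On $A$, none occurs for $y\in E_{m_i}$. Revealing the levels from left to right, we get
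$$\bbP\big[A,\ |E_{m_i}|>M\text{ for all }i\big]\le\psi(M)^{\lfloor(\theta r-1)/K\rfloor}\le Ce^{-\zeta r}$$
for a suitable constant $M$.

Now let $m=m_i$. Consider the event that $1\le|E_m|\le M$ and that the cluster of $0$ in $\lint0,m\rint$ stays within transverse distance $2L$. It depends only on the edges of this slab. Conditionally on them, with probability at least $c(1-p)^M$, all edges from $E_m$ to level $m+1$ are closed and $0$ is connected to infinity through the negative levels. Every $y\in E_m$ then has $\BK(y)>m$. So the event has probability at most $C(4L+1)^{d-1}\bbP[\BK(0)>m]$. We conclude by summing over $i$, using \eqref{eq:zeta} and taking $\theta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geo}]
Let $r(x)$ be the smallest value of $|I|-1$ such that $x$ is $I$-wide, with $r(x)=\infty$ if there is no such $I$. We claim that for $r\le r_*$,
\begin{equation}\label{eq:grow}
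\text{if $r(x)>r$ and the cluster of $x$ is not contained in $B(x,L)$, then $A_r(x)$ occurs.}
\end{equation}
Start with $I=\{x_1\}$. As long as $|I|\le r$ we have $C_I(x)\subset B(x,L)$, so an open edge leaves the slab from $C_I(x)$. Add the level of its other endpoint to $I$. At each stage $C_I(x)$ meets both extreme levels, which proves \eqref{eq:grow}.

Choose $\zeta'\in(bd/\alpha,\zeta)$. By Lemma \ref{lem:tube}, w.h.p.\ no event $A_{r_*}(x)$ occurs. For each level $j$ fix an interval $I_j\ni j$ with $K$ levels, and let $a(v)$ be an $I_{v_1}$-wide site given by Lemma \ref{lem:slab}(a).

Suppose that $r(x),r(y)\le r_*$, $|x_1-y_1|\le1$ and $|x-y|\le3L$. Then $x$ and $y$ are both $I$-wide for some $I$ with $K\le|I|\le r(x)+r(y)+K$, and Lemma \ref{lem:slab}(b) applies. In particular all the anchors, and all the sites with $r(x)\le r_*$, lie in one cluster. By \eqref{eq:grow} every other site $x$ has its cluster in $B(x,L)$. So this cluster is $\cC$, and (G2) and (G3) hold with $\tau_x:=e^{br(x)}\le N^\alpha$.

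The number of $I_j$-wide sites of level $j$ has mean at least $cs$ and variance $\lesssim s$. Since $s\ge N^2$, Chebyshev's inequality and a union bound over $j$ give (G1).

For (G4), let $r=\lfloor\alpha b^{-1}\log R\rfloor$. If $x\in\cC$ and $\tau_x>R^\alpha$, then $A_r(x)$ occurs. In a ball of radius $e^{b(r+1)/\alpha}\ge R$, the expected number of sites where $A_r$ occurs is at most some $m\lesssim1$. Split the ball into $(4L+1)^d$ classes, within each of which the events are independent. By Chernoff's bound, each class contains more than $2m+L$ such sites with probability at most $e^{-L}$. A union bound over $r$ and the balls concludes the proof.
\end{proof}

From now on, except in Section \ref{sec:trap}, the environment is a fixed regular one and $k\in\lint1,n-1\rint$ is arbitrary. Regularity is invariant under the left-right reflection, so statements about particles have counterparts for holes.

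\subsection{Moving particles}

For $x,y\in\cC$ with $x_1\le y_1$, not necessarily neighbors, set
$$\cE_{x,y}(g):=\sum_\eta\pi(\eta)\,\eta_x(1-\eta_y)\,[g(\eta^{xy})-g(\eta)]^2 .$$
This is symmetric in $x,y$ when $x_1=y_1$. For $A\subset\Lambda$, let $\cE_A$ be the sum of $\cE_{x,y}$ over the open edges of $\cC$ with both ends in $A$. Set $\fe(v):=\cE_{B(v,L^2)}$. Then $\cE_\Lambda\le\cE$ and $\sum_v\fe(v)\lesssim\cE$.

\begin{lemma}\label{lem:move}
\begin{itemize}
\item[(i)] If $x^0,\dots,x^m\in\cC$ have nondecreasing levels, then $\cE_{x^0,x^m}\le4m\sum_{i=1}^m\cE_{x^{i-1},x^i}$.
\item[(ii)] If $x_1\le y_1$ and $x,y$ are joined by a self-avoiding open path $\Gamma$ with $m$ edges and oscillation $r$, then $\cE_{x,y}\le Cm^7e^{br}\cE_\Gamma$.
\item[(iii)] If $\mu=f\pi$ is a probability measure and $y_1\ge x_1+L$, then
$$\mu(\eta_x=1,\eta_y=0)\le2\cE_{x,y}(\sqrt f)+2e^{-bL}.$$
\end{itemize}
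\end{lemma}

The coefficient of $r$ in (ii) is what will produce the correct exponent.

\begin{proof}
(i) After erasing loops we may assume that the sites are distinct. Let $x^0$ be occupied and $x^m$ empty. Exchange successively the contents of
$$(x^0,x^1),\dots,(x^{m-1},x^m),(x^{m-2},x^{m-1}),\dots,(x^0,x^1).$$
The result is $\eta^{x^0x^m}$. Each exchange either does nothing or moves a particle from some $x^{i-1}$ to $x^i$, so $\pi$ never decreases. The configuration at a given step determines $\eta$. The Cauchy--Schwarz inequality gives the claim.

(ii) We use the following procedure to transfer a particle along a path to an empty site. The particle advances while the next site is empty. Suppose it stands at $v$, in front of a run of occupied sites followed by an empty site $v'$. We advance each particle of the run by one step, the front one first, and then the particle at $v$. The net effect is a jump from $v$ to $v'$, and we continue from $v'$.

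Each edge is used once. Remove the transferred particle from the initial configuration and call the result $\eta'$. Every intermediate configuration has the form
$$\eta'+\ind_{v}\qquad\text{or}\qquad\eta'+\ind_v+\ind_{v'}-\ind_{v''},$$
where in the second case $v$ and $v'$ are adjacent to sites of the path which are occupied in $\eta'$.

Now let $\eta_x=1$ and $\eta_y=0$. Let $z$ be an occupied site of $\Gamma$ of smallest level. Transfer a particle from $z$ to $y$, and then, if $z\ne x$, one from $x$ to $z$. Since $y_1\ge x_1$, during both transfers the intermediate configuration $\xi$ satisfies
$$U(\xi)-U(\eta)\ge v_1-z_1\qquad\text{or}\qquad U(\xi)-U(\eta)\ge v_1+v'_1-v''_1-z_1 ,$$
according to its form. In the second case $v_1,v_1'\ge z_1-1$, by the choice of $z$. In both cases $U(\xi)-U(\eta)\ge-r-2$, that is, $\pi(\eta)\le e^{b(r+2)}\pi(\xi)$. Moreover $\xi$ and $\eta$ differ at no more than six sites, all on $\Gamma$. So each $\xi$ arises from at most $(m+2)^6$ configurations $\eta$. We conclude by the Cauchy--Schwarz inequality over the $m$ steps.

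(iii) Use $f(\eta)\le2\big(\sqrt{f(\eta)}-\sqrt{f(\eta^{xy})}\big)^2+2f(\eta^{xy})$, and note that $\pi(\eta)\le e^{-bL}\pi(\eta^{xy})$ when $\eta_x=1$ and $\eta_y=0$.
\end{proof}

For $w\in\bbZ^d$ with $w_1\ge0$, fix a shortest lattice path $\Gamma_w$ from $0$ to $w$. Apply (i) to the anchors along a translate of $\Gamma_w$, and apply (ii) and (G3) to each step. We obtain
\begin{equation}\label{eq:anch}
\cE_{a(v),a(v+w)}\lesssim|w|\sum_{w'\in\Gamma_w}\fe(v+w'),\qquad\text{hence}\qquad\sum_v\cE_{a(v),a(v+w)}\lesssim|w|^2\cE ,
\end{equation}
where the last sum is over the $v$ with $v,v+w\in\Lambda$. Adding the steps from $x$ to $a(x)$ and from $a(y)$ to $y$ gives
\begin{equation}\label{eq:loc}
\cE_{x,y}\lesssim(\tau_x+\tau_y)\min(\fe(x),\fe(y))\qquad\text{for }x,y\in\cC,\ x_1\le y_1,\ |x-y|\le5L.
\end{equation}

\subsection{Graphical construction}\label{sec:graph}

Give each oriented open edge $(x,y)$ a Poisson clock of rate $e^{b(y_1-x_1)/2}$. When it rings, a particle at $x$ jumps to $y$ if $y$ is empty. We write $\bP$ and $\bE$ for the law and expectation of the resulting process $(\eta(t))_{t\geq0}$.

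Start a walker at $x$ at time $t$, and let it follow every ring of an edge leaving its position. It is a biased random walk on $\cC$, independent of the past. After a ring of $(x,y)$ with $x$ occupied, the site $y$ is occupied, whether or not a jump took place. Therefore, \textit{if $x$ is occupied at time $t$, the walker sits on an occupied site at all later times}. This is the usual first class particle.

\subsection{Equilibrium estimates}

Let $j_*$ be a level such that
\begin{equation}\label{eq:fermi}
\sum_{j>j_*}s_j\le k\le\sum_{j\ge j_*}s_j .
\end{equation}
This is the position of the surface of the pile. In any configuration there are at least as many holes at levels $j\ge j_*$ as particles at levels $j<j_*$.

Let $A\subset\cC$ lie in the levels $j\le j_*-h$, with $h>0$, and suppose that $A$ is fully occupied. Move its particles to holes at levels $j\ge j_*$, following any fixed rule. This multiplies $\pi$ by at least $e^{bh|A|}$, and each image has at most $n^{|A|}$ preimages. Hence
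\begin{equation}\label{eq:equil}
\pi(\eta_x=1\text{ for all }x\in A)\le(ne^{-bh})^{|A|}.
\end{equation}

Set $W:=2L^{C_0+1}$. The distance of a configuration from equilibrium will be measured by the energy
$$\Phi(\eta):=\sum_{x:\,x_1<j_*-W}(j_*-x_1)\,\eta_x+\sum_{x:\,x_1>j_*+W}(x_1-j_*)(1-\eta_x).$$
The set of \textit{deep} sites is $D:=\{x\in\cC:\tau_x>N^{\kappa-1}\}$. We let $\Phi^D$ be the part of $\Phi$ which comes from $x\in D$. Since $\kappa-1\ge\alpha/2$, property (G4) with $R=N^{1/2}$ gives
\begin{equation}\label{eq:D}
|D|\lesssim N^{d/2}\le N^{-1/2}s .
\end{equation}

\section{Functional inequalities in a regular environment}\label{sec:static}

Let $H(\mu|\pi)$ denote relative entropy. In this section we prove the following two bounds.

\begin{proposition}\label{prop:gap}
We have $\trel\lesssim N^\kappa$.
\end{proposition}

\begin{proposition}\label{prop:ent}
For every probability measure $\mu=f\pi$,
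$$H(\mu|\pi)\lesssim N^\kappa\,\cE(\sqrt f)+\mu(\Phi^D)+1 .$$
\end{proposition}

Both proofs go through a Dirichlet form with long transverse jumps,
$$\cD:=\frac1s\sum_{x,y\in\cC:\ 0\le y_1-x_1\le2W}\cE_{x,y}.$$
By Lemma \ref{lem:move}(i) and \eqref{eq:loc}, $\cE_{x,y}\lesssim\tau_x\fe(x)+\tau_y\fe(y)+\cE_{a(x),a(y)}$. Summing, and using \eqref{eq:anch} and $\tau\le N^\alpha$, we get
\begin{equation}\label{eq:DE}
\cD\lesssim N^\kappa\cE .
\end{equation}

\subsection{Proof of Proposition \ref{prop:gap}}

We use the following result of Caputo and Martinelli \cite[Theorem 1.1]{CM03}. Consider a system of consecutive levels with exactly $s_0$ sites each, with any number of particles and the measure proportional to $e^{bU}$. Then
\begin{equation}\label{eq:CM}
\Var(g)\le\frac{C(b)}{s_0}\sum_{x,y:\ y_1=x_1+1}\cE_{x,y}(g).
\end{equation}
Our levels have unequal sizes. Let $s_0:=\lceil\delta s\rceil$, and let $S$ be the union of independent uniform subsets of size $s_0$ of the sets $\cC_j$. Consider the Markov chain which draws $S$ and resamples $\eta$ on $S$ according to $\pi$ given the rest.

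Take two configurations which differ only at two sites $x$ and $y$, and use the same $S$ for both. If $x,y\in S$, which has probability at least $\delta^2/2$, they can be made to coalesce. If $x,y\notin S$, we use the same resampling. Otherwise the numbers of particles in $S$ differ by one, and the two resamplings can be coupled so as to differ at a single site. To see this, run the graphical construction of any irreducible exclusion process on $S$ with these equilibrium measures, starting from nested configurations, and let time go to infinity.

The chain thus contracts the Hamming distance by a factor $1-\delta^2/2$ on average, and its spectral gap is at least $\delta^2/2$ \cite[Theorems 13.1 and 14.6]{LP17}. This means that
$$\Var_\pi(g)\le2\delta^{-2}\,E_S\,\pi\big[\Var_\pi(g\,|\,\eta_{\cC\setminus S})\big].$$
By \eqref{eq:CM} the right side is at most $C\cD(g)$, and \eqref{eq:DE} concludes the proof. \qed

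\subsection{From the entropy to the energy}

\begin{lemma}\label{lem:ent}
For every probability measure $\mu=f\pi$, we have $H(\mu|\pi)\lesssim\cD(\sqrt f)+\mu(\Phi)+1$.
\end{lemma}

\begin{proof}
Let $k_j$ and $\bar k_j$ be the numbers of particles and holes in $\cC_j$. Write $\mathbf k=(k_j)$, $\rho_j=k_j/s_j$ and $\bar\rho_j=1-\rho_j$. Given $\mathbf k$, the measure $\pi$ is a product of uniform measures. The uniform measure on configurations of $m$ sites with a given number of particles satisfies
$$\mathrm{Ent}(g^2)\le\frac{C\log m}m\sum_{x,y}\cE_{x,y}(g),$$
by the logarithmic Sobolev inequality for the Bernoulli--Laplace model \cite{LeeYau98}. By tensorization and the chain rule for entropy,
$$H(\mu|\pi)\le C(\log N)\,\cD(\sqrt f)+\mu\big[-\log\pi(\mathbf k)\big].$$
Let $\cW$ be the set of levels within distance $W$ of $j_*$. For $i<j$ set
$$\Delta_{ij}:=\Big(\sqrt{\rho_i\bar\rho_j}-\sqrt{e^{-b(j-i)}\bar\rho_i\rho_j}\Big)^2,\qquad\Sigma:=s\sum_{i<j\text{ in }\cW}\Delta_{ij}.$$
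It suffices to prove that
\begin{equation}\label{eq:two}
\mu(\Sigma)\lesssim\cD(\sqrt f)+1,\qquad\text{and}\qquad-\log\pi(\mathbf k)\lesssim\Sigma+\Phi+1\ \text{ pointwise}.
\end{equation}

\textit{First bound.} Fix $i<j$ in $\cW$ and let $q=e^{-b(j-i)}$. Set
$$X=k_i\bar k_j,\quad Y=q\,\bar k_ik_j,\quad X^+=(k_i+1)(\bar k_j+1),\quad Y^+=q(\bar k_i+1)(k_j+1).$$
We have
$$\sum_{x\in\cC_i,\,y\in\cC_j}\cE_{x,y}(\sqrt f)=\sum_{\eta,x,y}\eta_x(1-\eta_y)\Big(\sqrt{\mu(\eta)}-\sqrt{q\mu(\eta^{xy})}\Big)^2 .$$
In each term use $(u-v)^2\ge(1-t)u^2+(1-t^{-1})v^2$, with $t^2=Y^+(\eta)/X(\eta)=Y(\eta^{xy})/X^+(\eta^{xy})$. The sum is then at least $\mu[X-\sqrt{XY^+}+Y-\sqrt{YX^+}]$. Since $X^+\le X+3s$ and $Y^+\le Y+3s$, the integrand is at least
$$\big(\sqrt{X+3s}-\sqrt{Y+3s}\big)^2-6s\ge\tfrac12(\sqrt X-\sqrt Y)^2-9s\ge\tfrac12\delta^2s^2\Delta_{ij}-9s .$$
Dividing by $s$ and summing over $i,j$ gives the first bound in \eqref{eq:two}.

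\textit{Second bound.} Let $\cW'$ be the set of levels within distance $W/2$ of $j_*$. Given $J\in\cW'$ and $\theta_J\in[1/s,1-1/s]$, let $\nu$ be the product measure whose density $\theta_j$ at level $j$ is defined by
$$\theta_j/\bar\theta_j=e^{b(j-J)}\theta_J/\bar\theta_J,\qquad\bar\theta_j:=1-\theta_j.$$
Since $\pi$ is $\nu$ conditioned on having $k$ particles, $\pi(\mathbf k)\ge\prod_j\nu(k_j)$. This holds for every choice of $J$ and $\theta_J$, so we may choose them depending on $\mathbf k$.

For $j<j_*-W$ we have $\theta_j\le se^{-bW/2}$ and $-\log\nu(k_j)\le k_j\log(1/\theta_j)+2s\theta_j$. Together with the symmetric bound for $j>j_*+W$, this shows that the levels outside $\cW$ contribute $\lesssim\Phi+1$.

For $j\in\cW$, the standard lower bound on binomial probabilities gives $-\log\nu(k_j)\le s_jH(\rho_j|\theta_j)+\log(s+1)$, where $H$ is the relative entropy of two Bernoulli laws. The two-point logarithmic Sobolev inequality \cite[Theorem A.2]{DSC96} gives
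$$H(\rho_j|\theta_j)\le C\log\Big(\frac1{\theta_j\wedge\bar\theta_j}\Big)\,h_j\lesssim h_j,\qquad h_j:=\Big(\sqrt{\rho_j\bar\theta_j}-\sqrt{\bar\rho_j\theta_j}\Big)^2\le1 .$$
It remains to choose $J$ and $\theta_J$ such that $s\sum_{j\in\cW}h_j\lesssim\Sigma+\Phi+1$. If $\theta_J=\rho_J$, a direct computation gives
\begin{equation}\label{eq:hj}
h_j\le\Delta_{jJ}/\bar\rho_J\quad(j<J),\qquad h_J=0,\qquad h_j\le\Delta_{Jj}/\rho_J\quad(j>J).
\end{equation}
Let $\delta':=e^{-b/2}/4$. Call level $j$ \textit{light} if $\rho_j<\delta'$ and \textit{heavy} if $\bar\rho_j<\delta'$.

\textit{Case 1: some $J\in\cW'$ is neither light nor heavy.} Take $\theta_J=\rho_J$ and use \eqref{eq:hj}.

\textit{Case 2: $N\in\cW'$ and level $N$ is light.} Take $J=N$. If $\rho_N>0$, take $\theta_N=\rho_N$ and use \eqref{eq:hj}. If $\rho_N=0$, take $\theta_N=1/s$. Then $h_N\le1/s$, and $h_j\le\rho_j+\theta_j\le\Delta_{jN}+1/s$ for $j<N$. The case where $1\in\cW'$ and level $1$ is heavy is symmetric.

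\textit{Case 3: none of the above.} Take $J=j_*$ and $\theta_J=1/2$. As $h_j\le1$, it is enough to show that $\Sigma+\Phi+1\ge cs$. If $\cW'$ contains a light and a heavy level, it contains two consecutive such levels, and for them $\Delta_{j,j+1}\ge c$. Otherwise, by symmetry, all the levels of $\cW'$ are light. As Case 2 fails, $j:=j_*+W/2$ is a level, and it is light. By \eqref{eq:fermi}, $\sum_{i\le j_*}k_i\ge\bar k_j\ge\delta s/2$. For $i\le j_*$ in $\cW$ we have $\Delta_{ij}\ge\rho_i/4-e^{-bW/2}$. Hence $\delta s/2\le\Phi+4\Sigma+1$.
\end{proof}

\subsection{From the energy to the Dirichlet form}

For $v\in\Lambda$ write $\hat\eta_v:=\eta_{a(v)}$. We count the pairs of anchors which are in the wrong order:
$$J_v:=\frac1s\sum_{v'\in\Lambda:\ v'_1\ge v_1+L}\hat\eta_v(1-\hat\eta_{v'}).$$

\begin{lemma}\label{lem:inv}
For every probability measure $\mu=f\pi$, we have $\sum_v\mu(J_v)\lesssim N^2\cE(\sqrt f)+\err$.
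\end{lemma}

\begin{proof}
For $w\in\bbZ^d$ with $w_1\ge L$, let $I(w):=\sum_v\mu(\hat\eta_v=1,\hat\eta_{v+w}=0)$, the sum being over the $v$ with $v,v+w\in\Lambda$. By Lemma \ref{lem:move}(iii) and \eqref{eq:anch},
$$I(w)\lesssim|w|^2\cE(\sqrt f)+\err .$$
Moreover $I(w+w')\le I(w)+I(w')$, since a sequence of zeros and ones which starts with a one and ends with a zero has a one followed by a zero.

Let $w_1=h$ and $|w|\le N$. Write $w$ as a sum of $\lfloor h/L\rfloor$ vectors with first coordinate in $[L,2L]$ and norm at most $CLN/h$. We get $I(w)\lesssim h^{-1}N^2\cE(\sqrt f)+\err$. Now average over the $s$ transverse displacements and sum over $h\le N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ent}]
By Lemma \ref{lem:ent} and \eqref{eq:DE}, it suffices to show that $\mu(\Phi-\Phi^D)\lesssim N^\kappa\cE(\sqrt f)+1$.

Let $h=j_*-x_1>W$. By \eqref{eq:fermi} and (G1), every configuration has at least $\delta s(h-3L)$ holes at levels $j\ge x_1+3L$. By \eqref{eq:D}, at least $\delta sh/2$ of them lie outside $D$. With the symmetric statement for particles, this gives
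$$\Phi-\Phi^D\le\frac Cs\sum_{x,y\in\cC\setminus D:\ y_1\ge x_1+3L}\eta_x(1-\eta_y).$$
With $x^+=x+Le_1$ and $y^-=y-Le_1$ we have
$$\eta_x(1-\eta_y)\le\eta_x(1-\hat\eta_{x^+})+\hat\eta_{x^+}(1-\hat\eta_{y^-})+\hat\eta_{y^-}(1-\eta_y).$$
The middle terms contribute at most $C\sum_vJ_v$, which is handled by Lemma \ref{lem:inv}. By Lemma \ref{lem:move}(iii) and \eqref{eq:loc}, the first term has mean $\lesssim N^{\kappa-1}\fe(x)+\err$, with $\fe$ evaluated at $\sqrt f$. For each $x$ there are at most $Ns$ sites $y$, so these terms contribute $\lesssim N^\kappa\cE(\sqrt f)+\err$. The last term is treated in the same way.
\end{proof}

\section{Lower bounds on the mixing time}\label{sec:lb}

The two subsections below prove the two bounds in Theorem \ref{th:lb}.

\subsection{A lower bound from transverse diffusion}

Let $\varphi(x)=\cos(2\pi x_2/N)$ and $g(\eta)=\sum_x\varphi(x)\eta_x$. Let $m_j:=\pi[k_j\bar k_j]/(s_j(s_j-1))$, which is the probability that two given sites of $\cC_j$ carry respectively a particle and a hole. The $m_j$ are not all zero. Only jumps in the second coordinate change $g$, so
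$$\cE(g)\le CN^{-2}s\sum_jm_j .$$
Let $\bar\varphi_j$ be the average of $\varphi$ over $\cC_j$. The formula for sampling without replacement gives
$$\Var_\pi(g)\ge\pi\big[\Var_\pi(g\,|\,\mathbf k)\big]=\sum_jm_j\sum_{x\in\cC_j}(\varphi(x)-\bar\varphi_j)^2 .$$
If $c$ is small, at most $\delta s/2$ sites of a level satisfy $|\varphi(x)-\bar\varphi_j|\le c$. By (G1), the inner sum is therefore at least $c's$. Hence $\trel\ge cN^2$ in every regular environment.

\subsection{A lower bound from the deepest trap}\label{sec:trap}

We may assume that $p<1$ and $\gep<d/\gamma$. Let $h:=\lfloor b^{-1}(d/\gamma-\gep/2)\log N\rfloor$, and let $\cT_x$ be the cluster of $x$ in the levels $j\ge x_1-h$. Call $x$ a \textit{trap} if $\cT_x\subset B(x,L)$ and $x$ is connected to distance $2L$.

In $\bbZ^d$, consider the nested cubes of sides $2^iL$, $i\ge0$, which are transversally centered at $0$ and whose left face is at level $-h$. By \eqref{eq:good} they are all good with probability at least $1-Ce^{-cL}$. Their crossing clusters are then nested, so $\cT_0$ is either infinite or contained in $B(0,L)$. By \eqref{eq:zeta},
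$$\bbP[0\text{ is a trap}]\ge\bbP[\BK(0)>h]-Ce^{-cL}\ge N^{-d+c}.$$
This event depends only on the edges in $B(0,2L)$. So w.h.p.\ there is a trap $x$ with $\delta N/8\le x_1\le\delta N/4$. By (G1) it belongs to $\cC$.

For $k\le n/2$, (G1) and \eqref{eq:fermi} give $j_*\ge\delta N/2$. Let $g$ be the indicator that $\cT_x$ contains a particle. By \eqref{eq:equil}, $\pi(g)\le e^{-cN}$. The value of $g$ can drop to zero only when $\cT_x$ contains a single particle, located at a site $y$ of level $x_1-h$. Therefore
$$\cE(g)\le\sum_{y\in\cT_x:\ y_1=x_1-h}\pi(\eta_y=1,\eta_x=0)\le|\cT_x|\,e^{-bh}\,\pi(\eta_x=1)\lesssim e^{-bh}\,\Var_\pi(g).$$
This gives $\trel\ge N^{d/\gamma-\gep}$ for all $k\le n/2$, and completes the proof of Theorem \ref{th:lb}. \qed

\medskip

The same function satisfies $\mathrm{Ent}_\pi(g^2)\ge cN\pi(g)$. So the constant in the logarithmic Sobolev inequality is at least $N^{1+d/\gamma-o(1)}$, which exceeds the mixing time by a power of $N$ as soon as $\gamma<d$.

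\section{Upper bound on the mixing time}\label{sec:ub}

Let $\mu_t=f_t\pi$ be the law at time $t$ of the process with an arbitrary initial law, and let $H_t:=H(\mu_t|\pi)$. The classical bound $\partial_tH_t\le-4\cE(\sqrt{f_t})$ shows that $H_t$ is nonincreasing and that
\begin{equation}\label{eq:diss}
\int_0^\infty\cE(\sqrt{f_t})\,\dd t\le H_0 .
\end{equation}
In this section $\gep=1/M$ for an integer $M\ge4$, and
$$T:=N^\kappa+N^{2\alpha\gep}\max_{N^{1/4}\le R\le N}R^\alpha(N/R)^2 .$$

\subsection{Deducing the mixing time from the occupation of deep traps}

\begin{proposition}\label{prop:deep}
For every initial law and every $\Theta>0$,
$$\int_0^\Theta\mu_t(\Phi^D)\,\dd t\lesssim TH_0+N^{-1/2}\int_0^\Theta(H_t+1)\,\dd t .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:ub}]
Integrate Proposition \ref{prop:ent} in time and use \eqref{eq:diss} and Proposition \ref{prop:deep}. The term $N^{-1/2}\int H_t$ can be absorbed into the left side. So for some power $\ell$ of $\log N$,
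$$\Theta H_\Theta\le\int_0^\Theta H_t\,\dd t\le\ell\,(TH_0+\Theta).$$
With $\Theta=2\ell T$ we get $H_\Theta\le H_0/2+\ell$. Since $H_0\le-\log\min\pi\le CN^{d+1}$, after $C\log N$ iterations we reach a time $t_0\lesssim T$ with $H_{t_0}\le3\ell$.

We have $\mu_{t_0}[(\log f_{t_0})_+]\le3\ell+1\le4\ell$, so the event $\{\log f_{t_0}\le32\ell\}$ has $\mu_{t_0}$-probability at least $7/8$. Let $\mu'$ be $\mu_{t_0}$ conditioned on this event. It is within $1/8$ of $\mu_{t_0}$ in total variation, and its density is at most $2e^{32\ell}$. Contraction in $L^2(\pi)$ gives
$$\|\mu'P_t-\pi\|_{\mathrm{TV}}\le e^{16\ell-t/\trel}.$$
With Proposition \ref{prop:gap}, we conclude that $\tmix\lesssim T$ in every regular environment and for every $k$.

If $\gamma>d/2$, choose $\alpha<2$ and $2\alpha\gep\le(2-\alpha)/4$. Then $T\le2N^2$. Otherwise $\alpha>2$ and $T\le2N^{\alpha(1+2\gep)}$, and we take $\alpha$ close to $d/\gamma$ and $\gep$ small.
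\end{proof}

It remains to prove Proposition \ref{prop:deep}. By symmetry we only treat the part of $\Phi^D$ which comes from particles. It is a sum over the $x\in D$ with $h_x:=j_*-x_1>W$.

\subsection{The scale of a deep site}

For $0\le i\le M$ let
$$R_i:=N^{i\gep},\qquad D_i:=\{y\in\cC:\tau_y>R_i^\alpha\},$$
so that $D_M=\emptyset$. For $x\in D$, let $i(x)$ be the smallest $i\ge0$ such that $B(x,R_i)\cap D_{i+1}=\emptyset$. Since $x\notin D_{i(x)+1}$ and $\tau_x>N^{\alpha/2}$, we have $N^{1/4}\le R_{i(x)}\le N^{1-\gep}$.

\begin{lemma}\label{lem:scale}
\begin{itemize}
\item[(i)] For each $i$, a site belongs to $\lesssim1$ of the balls $B(x,R_i)$ with $x\in D$ and $i(x)=i$.
\item[(ii)] Let $x\in D$ and $R=R_{i(x)}$. If $A\ni x$ is a connected subset of $\cC$ with $4L^{C_0}\le|A|\le R$, then
\begin{equation}\label{eq:animal}
|A\setminus D_1|\ge|A|/2\qquad\text{and}\qquad\sum_{y\in A}\tau_y\lesssim N^{\alpha\gep}R^\alpha .
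\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $i(x)=i$, there are sites $y^l\in D_{l+1}\cap B(x,R_l)$ for all $l<i$. Suppose that $x\in B(v,R_i)$. Then $y^{i-1}\in D_i\cap B(v,2R_i)$, and $y^{l-1}\in D_l\cap B(y^l,2R_l)$ for $1\le l<i$, and $|x-y^0|\le1$. By (G4) there are at most $CL^{C_0}$ choices at each of these boundedly many steps.

(ii) By walking around a spanning tree, we can cover $A$ with $1+2|A|/R_l$ balls of radius $R_l$. By (G4),
$$|A\cap D_l|\le L^{C_0}(1+2|A|/R_l).$$
The case $l=1$ gives the first claim. Since $A\subset B(x,R)$ does not meet $D_{i(x)+1}$,
$$\sum_{y\in A}\tau_y\le R\,R_1^\alpha+\sum_{l=1}^{i(x)}|A\cap D_l|\,R_{l+1}^\alpha\lesssim N^{\alpha\gep}\sum_{l=0}^{i(x)}R\,R_l^{\alpha-1}.$$
As $\alpha\ge1$, the second claim follows.
\end{proof}

\subsection{A particle leaving a trap}

In this subsection we fix $x\in D$ with $h:=h_x>W$. We set
$$R:=R_{i(x)},\qquad r:=\lfloor\min(R,h)/20\rfloor,\qquad m_0:=\Big\lceil\frac{s}{2(2L+1)^{d-1}}\Big\rceil,$$
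and note that $r\ge4L^{C_0}$. We introduce two sets of configurations:
\begin{align*}
G&:=\{\text{some site of }(\cC\setminus D_1)\cap B(x,r)\text{ is occupied}\},\\
F&:=\{\text{at least $m_0$ particles lie at levels }j\le j_*-h/4\}.
\end{align*}
The set $F$ accounts for the possibility that the pile submerges the trap. The first lemma says that an occupied trap forces the process to spend time in $G$.

\begin{lemma}\label{lem:walk}
There is $u\lesssim N^{\alpha\gep}R^\alpha$, depending on $x$ only through $R$, such that for all $t\ge0$
$$\mu_t(\eta_x=1)\lesssim\frac1r\int_t^{t+u}\mu_{t'}(G\setminus F)\,\dd t'+\frac{H_t+1}{hs}.$$
\end{lemma}

\begin{proof}
Consider the walker of Section \ref{sec:graph} started from $x$. Let $\sigma$ be the time it needs to visit $r$ distinct sites, and let $A\subset B(x,r)$ be the set of these sites.

For the walk started from $y$ and killed outside $B(x,r)$, the expected time spent at $y$ equals $e^{by_1}$ times the effective resistance from $y$ to the complement of $B(x,r)$. Here an open edge $\{z,z'\}$ has conductance $e^{b(z_1+z_1')/2}$. Follow the paths given by (G3) from $y$ to $a(y)$, $a(y+e_1)$, $a(y+2e_1)$, and so on, up to level $x_1+r+1\le j_*$. The resistance is thus
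$$\lesssim\tau_ye^{-by_1}+\sum_{m\ge0}e^{-b(y_1+m)}\lesssim\tau_ye^{-by_1}.$$
By the strong Markov property and \eqref{eq:animal},
$$\bE[\sigma]\lesssim\bE\Big[\sum_{y\in A}\tau_y\Big]\lesssim N^{\alpha\gep}R^\alpha .$$
We can therefore choose $u\lesssim N^{\alpha\gep}R^\alpha$ with $\bP[\sigma\le u-1]\ge1/2$.

Let $Z\le r$ be the number of sites of $A\setminus D_1$ which the walker first reaches within time $u-1$, and where it then stays for at least one unit of time. The jump rates are bounded. So the strong Markov property and the first bound in \eqref{eq:animal} give $\bE[Z]\ge cr$.

Now start the walker at time $t$. It is independent of $\eta(t)$. If $x$ is occupied at time $t$, the process spends time at least $Z$ in $G$ during $[t,t+u]$. Hence
$$cr\,\mu_t(\eta_x=1)\le\int_t^{t+u}\mu_{t'}(G\setminus F)\,\dd t'+r\,\bP\big[\eta(t')\in F\text{ for some }t'\in[t,t+u]\big].$$

By \eqref{eq:equil}, $\pi(F)\le(n^2e^{-bh/4})^{m_0}$. The stationary process therefore visits $F$ within time $u$ with probability at most $(1+Cnu)\pi(F)\le e^{-bhm_0/8}$. On path space, the relative entropy of the process started from $\mu_t$ with respect to the stationary one is $H_t$. By the entropy inequality, the last probability in the display is at most $8(H_t+\log2)/(bhm_0)$.
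\end{proof}

The second lemma says that time spent in $G\setminus F$ dissipates entropy.

\begin{lemma}\label{lem:G}
For every probability measure $\mu=f\pi$,
$$\mu(G\setminus F)\lesssim N^{\alpha\gep}\,\cE_{B(x,R)}(\sqrt f)+\frac1{hR^2}\sum_{v\in B(x,R)}\mu(J_v)+\err .$$
\end{lemma}

\begin{proof}
\textit{Step 1: from $G$ to a fixed anchor.} Let $v^0:=x+3re_1$. From any $y\in B(x,r)$ we can go to $v^0$ inside $B(x,3r)$, by steps whose first coordinate is in $[L,2L]$ and whose norm is at most $2L$. Suppose that $y\in\cC\setminus D_1$ is occupied and that $\hat\eta_{v^0}=0$. Consider $y$ followed by the anchors of the successive points. Somewhere in this sequence an occupied site is followed by an empty one. Anchors do not belong to $D_1$, so
$$\ind_G\le\hat\eta_{v^0}+\sum_{y,y'}\eta_y(1-\eta_{y'}),$$
where the sum is over $y,y'\in(\cC\setminus D_1)\cap B(x,R/2)$ with $y_1'\ge y_1+L$ and $|y-y'|\le5L$. By Lemma \ref{lem:move}(iii) and \eqref{eq:loc}, this sum has mean $\lesssim N^{\alpha\gep}\cE_{B(x,R)}(\sqrt f)+\err$.

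\textit{Step 2: spreading out.} Let $m_*$ be such that $R/16<2^{m_*}\le R/8$. For $1\le m\le m_*$ set $v^m:=v^{m-1}+w^m$, where the $w^m$ are independent and $w^m$ is uniform on $\{L\}\times\lint0,2^m-1\rint^{d-1}$. These points, and the paths $v^{m-1}+\Gamma_{w^m}$, stay in $B(x,R/2)$ and at levels $j\le x_1+h/4$. We have
$$\hat\eta_{v^0}\le\sum_{m=1}^{m_*}\hat\eta_{v^{m-1}}(1-\hat\eta_{v^m})+\hat\eta_{v^{m_*}} .$$
Since $d\ge3$, the point $v^m$ takes any given value with probability at most $4^{-m}$. Given $w^m$, the path $v^{m-1}+\Gamma_{w^m}$ thus contains a given site with probability at most $C(L+2^m)4^{-m}$. By Lemma \ref{lem:move}(iii) and \eqref{eq:anch}, the $m$-th term of the sum, averaged over $\mu$ and over the points, is
$$\lesssim(L+2^m)^24^{-m}\,\cE_{B(x,R)}(\sqrt f)+\err\lesssim\cE_{B(x,R)}(\sqrt f)+\err .$$

\textit{Step 3: the last anchor.} Each site is the anchor of at most $(2L+1)^{d-1}$ points. So outside $F$, in each level between $j_*-h/2$ and $j_*-h/4$, at least $s/2$ points $v'$ have $\hat\eta_{v'}=0$. These levels are at least $L$ to the right of $v^{m_*}$. Hence
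$$h\,\hat\eta_{v^{m_*}}\ind_{F^c}\le10J_{v^{m_*}} .$$
The point $v^{m_*}$ takes any given value with probability at most $CR^{-2}$. Adding the three estimates proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:deep}}

Fix $i$, and let $R=R_i$ and $u$ be as in Lemma \ref{lem:walk}. For $x\in D$ with $i(x)=i$ and $h_x>W$, combine Lemmas \ref{lem:walk} and \ref{lem:G}. Since $h_x/r\le CN/R$ and $r\ge1$, we obtain
$$h_x\,\mu_t(\eta_x=1)\lesssim\int_t^{t+u}\Big[N^{\alpha\gep}\frac NR\,\cE_{B(x,R)}(\sqrt{f_{t'}})+\frac1{R^2}\sum_{v\in B(x,R)}\mu_{t'}(J_v)\Big]\dd t'+\frac{H_t+1}s .$$
The error terms have been absorbed into the last term.

Sum over these $x$. By Lemma \ref{lem:scale}(i), each edge and each $v$ is counted $\lesssim1$ times. Using Lemma \ref{lem:inv} and \eqref{eq:D}, we get
$$\sum_xh_x\,\mu_t(\eta_x=1)\lesssim N^{\alpha\gep}\Big(\frac NR\Big)^2\int_t^{t+u}\cE(\sqrt{f_{t'}})\,\dd t'+N^{-1/2}(H_t+1).$$
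Now integrate over $t\in[0,\Theta]$. By \eqref{eq:diss}, the first term on the right contributes at most
$$N^{\alpha\gep}(N/R)^2\,u\,H_0\lesssim N^{2\alpha\gep}R^\alpha(N/R)^2H_0\le TH_0 .$$
Summing over the at most $M$ values of $i$, and adding the symmetric bound for holes, completes the proof. \qed

\end{document}
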